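\documentclass[twoside,12pt]{amsart}

\usepackage{amssymb}
\usepackage{latexsym}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemme}[theo]{Lemma}

\newcommand{\NN}{{\mathbb N}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\R}{{\mathcal R}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\pre}{{\rm pre}}
\newcommand{\suf}{{\rm suf}}
\newcommand{\fin}{\hfill $\Box$\medskip}

\begin{document}

\title{A strong theorem of Cobham for arbitrary substitutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction.}

Suppose some sets of integers are generated by substitutions. Is there an algorithm deciding the first-order statements that can be made about them with the help of addition? For substitutions of one constant length $k$ the answer is yes. These sets are definable in B\"uchi arithmetic $\B_k=(\NN,+,V_k)$, where $V_k(n)$ is the largest power of $k$ dividing $n$, and this structure is decidable \cite{Bu}. Bruy\`ere and Hansel \cite{BH} extended this to the structure $\B_U$ attached to any Pisot numeration system $U$.

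For two multiplicatively independent bases $k$ and $l$, Cobham \cite{Co} proved that only ultimately periodic sets are recognizable in both. Hansel conjectured the same for any two substitutions with independent dominant eigenvalues. Durand proved this for a large class of non-primitive substitutions \cite{Du1}, and later in general \cite{Du2}.

For constant lengths a stronger incompatibility is known. Villemaire \cite{Vi} showed that $(\NN,+,V_k,V_l)$ is undecidable. B\`es \cite{Be1} replaced $V_l$ by any $l$-recognizable set which is not ultimately periodic, and Hieronymi and Schulz \cite{HS} replaced $V_k$ in the same way. They call this the strong version of Cobham's theorem. We prove it in the full generality of Hansel's conjecture.

\begin{theo}
\label{strong}
Let $\alpha,\beta>1$ be multiplicatively independent. Let $x$ be $\alpha$-substitutive and $x'$ be $\beta$-substitutive. If neither is ultimately periodic, then $(\NN,+,x,x')$ is undecidable.
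\end{theo}

In the theorem of B\`es we can even drop the independence: no new substitutive set can be adjoined to B\"uchi arithmetic without losing decidability.

\begin{theo}
\label{maximal}
Let $U$ be a Pisot numeration system, for instance an integer base, and let $x$ be any substitutive sequence. Then $(\B_U,x)$ is decidable if and only if $x$ is $U$-automatic.
\end{theo}

This leads to a converse of the theorem of B\"uchi, Bruy\`ere and Hansel.

\begin{theo}
\label{converse}
Let $x^{(1)},\dots,x^{(k)}$ be substitutive sequences, at least one of which has an uncountable orbit closure. Then $(\NN,+,x^{(1)},\dots,x^{(k)})$ is decidable if and only if all the $x^{(i)}$ are automatic in one Pisot numeration system $U$. In that case $U$ can be chosen so that the structure defines the same relations as $\B_U$.
\end{theo}

The substitutions need not be primitive or growing, and no recurrence is assumed. We also obtain the strong version of the theorem of \cite{Be2}, in every dimension.

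\begin{coro}
\label{multi}
Let $U$ and $U'$ be Pisot numeration systems with multiplicatively independent roots. Let $X\subset\NN^d$ be $U$-recognizable and $X'\subset\NN^{d'}$ be $U'$-recognizable. If neither is definable in $(\NN,+)$, then $(\NN,+,X,X')$ is undecidable.
\end{coro}

In Theorem \ref{strong} one cannot conclude that multiplication is definable \cite{Sc}. In Theorem \ref{converse} the hypothesis on the orbit closure cannot be removed, as the last example of the paper shows, and we do not classify the decidable structures when it fails. For $k$-automatic sets, a dichotomy between defining $V_k$ and defining only the powers of $k$ is proved in \cite{BBS}.

Section \ref{prelim} is combinatorial. The fixed point of the substitution cannot in general be read from $x$, but we show that certain return times can be, up to boundedly many choices. Section \ref{undec} gives two criteria for undecidability. The first adapts the nested interval method of \cite{HS}; see \cite{KNO} for other recent work on such theories. The second is a variant of results of Elgot and Rabin \cite{ER} and Thomas \cite{Th}, of the kind used in \cite{Vi}. The three theorems are proved in Sections \ref{sec1}, \ref{sec2} and \ref{sec3}. The expansions of integers along the tree of a substitution are those of Dumont and Thomas \cite{DT}.

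\medskip

{\bf Sequences and substitutions.} We write $x_I$ for the factor of $x$ on the interval $I$. The {\it orbit closure} of $x$ is the closure of the set of its shifts. A {\it substitution} is a morphism $\sigma:A\to A^+$ with a letter $a_0$ which is a proper prefix of $\sigma(a_0)$, such that every letter occurs in the fixed point $y=\lim\sigma^n(a_0)$. Let $\alpha\geq1$ be the spectral radius of its matrix. For a letter to letter morphism $\phi$, the sequence $x=\phi(y)$ is called {\it $\alpha$-substitutive}. Allowing $\sigma$ to erase letters only replaces $\alpha$ by a power, and all morphic sequences are substitutive in this sense \cite[Section 2.4]{Du2}. A letter $a$ is {\it bounded} if $|\sigma^n(a)|$ is bounded, and {\it growing} otherwise.

A polynomial $\Pi=\sum\pi_kX^k$ acts on numerical sequences by $(\Pi W)_n=\sum\pi_kW_{n+k}$. A {\it recurrence sequence} is an integer sequence annihilated by a monic integer polynomial. We write $f\asymp g$ when $f/g$ eventually lies between two positive constants.

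\medskip

{\bf Structures and scales.} A {\it structure} is an expansion of $(\NN,+)$ by finitely many relations. A sequence $x$ stands for the sets $\{n; x_n=c\}$. A structure is {\it decidable} if its first-order theory is. A {\it definable family} consists of the sets defined by one formula as its parameters vary. Rational numbers with a fixed denominator are coded in the usual way.

A {\it scale of ratio} $\rho>1$ is a strictly increasing sequence $S$ of positive integers with $S_{n+1}/S_n\to\rho$. It is definable if its set of values is. We then represent the {\it index} $n$ by $S_n$, and speak of definable functions of the index. For a finite set $Z$ we put $S_Z=\sum_{n\in Z}S_n$. A structure {\it counts in base} $S$ if $S$ is definable, the finite sets of indices form a definable family, and $Z\mapsto S_Z$ is definable. Whenever we can quantify over finite sets of indices, we can quantify over words on a fixed alphabet and express that they belong to a regular language \cite{Bu}.

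\medskip

{\bf Pisot numeration systems.} A {\it Pisot number} is a real algebraic integer $\theta>1$ whose other conjugates have modulus less than $1$. A {\it Pisot numeration system with root} $\theta$ is a scale $U$ with $U_0=1$ which is annihilated by the minimal polynomial of $\theta$. A relation is {\it $U$-recognizable} if its greedy expansions form a regular language, and $x$ is {\it $U$-automatic} if the sets $\{n;x_n=c\}$ are $U$-recognizable. Let $V_U(n)$ be the least $U_j$ used in the expansion of $n$. By \cite{BH}, the structure $\B_U=(\NN,+,V_U)$ is decidable and defines exactly the $U$-recognizable relations.

The structure $\B_U$ counts in base $U$. Indeed, for $c$ large, a word on $\{0,1\}$ whose $1$'s are at least $c$ apart is greedy, so a finite set $Z$ is coded by $c$ integers whose sum is $U_Z$. Conversely, a structure which counts in base $U$ defines the value of a word of digits, hence all $U$-recognizable relations.

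\section{Return times in substitutive sequences.}
\label{prelim}

We use the following fact \cite[Proposition 4.7.62]{CN}.

\medskip

(B) {\it There are finitely many quintuples of words $(u,v,w,v',u')$ such that every factor of $y$ made of bounded letters is a factor of some $uv^kwv'^ku'$.}

\medskip

We distinguish a symbol $0$ and call its powers {\it blank}. A sequence is {\it reduced} if it has infinitely many non-blank symbols and only blank words have arbitrarily high powers in it.

\begin{lemme}
\label{reduce}
Let $x$ be $\alpha$-substitutive and not ultimately periodic. There is a reduced $\alpha$-substitutive sequence $\tilde x$ such that $(\NN,+,x)$ and $(\NN,+,\tilde x)$ define the same relations. If the orbit closure of $x$ is uncountable, so is that of $\tilde x$.
\end{lemme}
{\bf Proof.} We first check that only finitely many primitive words $v$ have all their powers in $x$. Consider the factors of $y$ that $\phi$ maps to powers of $v$. If they contain arbitrarily long blocks of bounded letters, (B) leaves finitely many possibilities for $v$. Otherwise, for every $n$, one of them contains $\sigma^n(a)$ for a growing letter $a$. The powers of two non-conjugate primitive words have no long common factor. So there are at most $|A|$ conjugacy classes of this second kind.

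Let $p$ be a common multiple of the lengths of these words. For $z$ in the orbit closure of $x$, put $\tilde z_i=0$ if $z_i=z_{i+p}$, and $\tilde z_i=(z_i,z_{i+p})$ otherwise. Then $z_i$ is read from the last non-blank $\tilde z_j$ with $j<i$ and $j\equiv i \bmod p$, or from $z_{[0,p)}$ if there is none. Hence $x$ and $\tilde x$ define each other, and $z\mapsto\tilde z$ is a finite-to-one map onto the orbit closure of $\tilde x$.

The sequence $\tilde x$ is not ultimately blank. If all powers of $w$ occur in it, then $\tilde z=www\cdots$ for some $z$. On each class modulo $p$, either $z$ is constant or $z_i$ is read from the next non-blank $\tilde z_j$, $j\geq i$. So $z$ is periodic. It then has period $p$, and $w$ is blank.

Finally, send each factor $b_0\cdots b_p$ of $y$ to the list of the first $|\sigma(b_0)|$ factors of length $p+1$ of $\sigma(b_0\cdots b_p)$. This substitution generates $\tilde x$. Its iterates have lengths $|\sigma^n(b_0)|$, so its spectral radius is $\alpha$. \fin

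In the rest of this section $x=\phi(y)$ is reduced. We replace $\sigma$ by a power so that:

\begin{enumerate}
\item[P1.] $\sigma(a)$ and $\sigma^2(a)$ contain the same letters, for every $a$;
\item[P2.] each irreducible diagonal block of the matrix is $[0]$, $[1]$, or has all its entries at least $2$;
\item[P3.] no eigenvalue other than $1$ is a root of unity.
\end{enumerate}

We set
$$
[w]_n=\phi\sigma^{n+|A|}(w),\qquad \ell_n(w)=|[w]_n|,\qquad T_n=\ell_n(a_0).
$$
By P1, the word $[a]_n$ is blank for all $n$ or for none. We call $a$ {\it dead} or {\it live} accordingly. Taking a further power, we assume that the maps sending a live letter $a$ to the first and to the last live letter of $\sigma(a)$ are idempotent. All these conditions pass to powers of $\sigma$.

For $w$ non-empty, $\ell_n(w)$ is an exponential polynomial in the non-zero eigenvalues, for all $n\geq0$. By P2 and Perron's theorem,
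\begin{equation}
\label{growth}
\ell_n(w)=p(n)\rho^n+O(\rho'^n),
\end{equation}
where $\rho\geq1$, $0<\rho'<\rho$, and $p$ is a polynomial with positive leading coefficient. In particular $T_n\sim cn^D\alpha^n$ for some $c>0$ and $D\in\NN$. A letter $a$ is {\it fast} if $\ell_n(a)\asymp T_n$. Otherwise $\ell_n(a)=o(T_n)$ and $a$ is {\it slow}.

For $a$ live, let $\pre_n(a)$ and $\suf_n(a)$ be the lengths of the longest blank prefix and suffix of $[a]_n$. If $\sigma(a)$ begins with $wa'$, where $a'$ is its first live letter, then $\pre_{n+1}(a)=\ell_n(w)+\pre_n(a')$. By idempotence and (\ref{growth}), $\pre_n(a)$ is ultimately zero or equivalent to some $cn^d\rho^n$. The same holds for $\suf_n(a)$.

For each $n$, the sequence $x$ is cut into the {\it tiles} $[y_i]_n$, which start at $P_n(i)=\ell_n(y_{[0,i)})$. In the decomposition $y=\sigma(y)$, position $i$ lies in the image of a position $i^+$, its {\it parent}. It follows there a prefix $w(i)$ of $\sigma(y_{i^+})$, and
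\begin{equation}
\label{parent}
P_n(i)=P_{n+1}(i^+)+\ell_n(w(i)).
\end{equation}
A position is live if its letter is.

A {\it run} is the blank block, possibly empty, between two consecutive non-blank symbols of $x$. Its {\it end} is the position of the second symbol. A {\it joint} is a pair $e=(i,j)$ of consecutive live positions with the same parent. For each $n$ it gives a run, whose length and end are
$$
g_n(e)=\suf_n(y_i)+\ell_n(y_{(i,j)})+\pre_n(y_j),\qquad p_n(e)=P_n(j)+\pre_n(y_j).
$$
Every run which is not inside a tile of level $0$ comes from exactly one pair $(e,n)$: here $n+1$ is the first level at which its two symbols lie in one tile. As $y_{[i,j]}$ is a factor of some $\sigma(a)$, there are only finitely many different sequences $(g_n(e))_n$.

We call a letter $a$ {\it branching} if it is live and occurs at least twice in $\sigma(a)$.

\begin{lemme}
\label{countable}
If no letter is branching, the orbit closure of $x$ is countable.
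\end{lemme}
{\bf Proof.} By a diagonal argument, a point $z$ of the orbit closure inherits nested tilings of all levels. The tiles containing a position $m$ are described by letters $b_n$ and words $w_n$, where $w_nb_n$ is a prefix of $\sigma(b_{n+1})$.

Suppose that for some $m$ their right ends tend to infinity. If all $b_n$ are dead, $z$ is ultimately blank. Otherwise the $b_n$ are ultimately live and in one irreducible block, which must be $[1]$. Then $(b_n,w_n)$ is ultimately constant, and it determines a tail of $z$. This gives countably many $z$.

Suppose now that the right ends are bounded for every $m$. For $m$ large the tiles containing $m$ avoid position $0$, so they have bounded lengths, and the $b_n$ are bounded letters. By (B), $z$ is ultimately periodic. \fin

\begin{lemme}
\label{period}
{\rm (1)} If $a$ is branching, the least period of $[a]_n$ is $\asymp\ell_n(a)$.

{\rm (2)} Let $\alpha>1$ and let $a$ be fast. Then $\sigma(a)$ contains a fast letter $b$ which occurs twice in $\sigma(b)$. If $a$ is live, the least period of $[a]_n$ is $\asymp T_n$.
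\end{lemme}
{\bf Proof.} (1) Write $\sigma(a)=wuaw'$, where $u$ begins with $a$, and define $u'$ by $\sigma(u)w=wu'$. The words $ua$ and $u'a$ begin with $a$ and occur in $\sigma^2(a)$. Every system of word equations in finitely many unknowns is equivalent to a finite subsystem \cite{AL}. So there is $K$ such that a morphism which identifies $\sigma^k(uu')$ and $\sigma^k(u'u)$ for $k\leq K$ does so for all $k$.

Suppose the least period $\pi$ of $[a]_{n+K+2}$ is at most $\ell_n(a)$. For $k\leq K$, the words $[ua]_{n+k}$ and $[u'a]_{n+k}$ occur in $[a]_{n+K+2}$, and the prefix of length $\pi$ of $[a]_{n+k}$ is primitive. Hence $[u]_{n+k}$ and $[u']_{n+k}$ are powers of this prefix. By the choice of $K$, the words $[u]_m$ and $[u']_m$ commute for all $m\geq n$. But $[u']_m$ is conjugate to $[u]_{m+1}$. So the non-blank words $[u]_m$, $m\geq n$, have conjugate primitive roots, while their lengths tend to infinity. This is impossible as $x$ is reduced. Thus $\pi>\ell_n(a)\asymp\ell_{n+K+2}(a)$.

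(2) The image of a fast letter contains a fast letter. In the resulting graph on the fast letters, take $b$ in a terminal strongly connected component reachable from $a$. If its block were $[1]$, we would have $\ell_{n+1}(b)=\ell_n(b)+o(T_n)$, contradicting $\alpha>1$. So P1 and P2 give the first assertion. If $b$ is live, (1) gives the second. If $b$ is dead, $[a]_n$ contains the blank word $[b]_{n-1}$ and a non-blank symbol, so its least period exceeds $\ell_{n-1}(b)$. \fin

Fix an integer $C\geq1$. For $q\geq0$ and $T\geq1$, let $\R_C(q,T)$ be the set of $t\in\NN$ for which there is a non-empty interval $I\subset[q-CT,q+CT]$ such that $x_I=x_{I+t}$ and the least period of $x_I$ is at least $T/C$. This is a definable family of $(\NN,+,x)$. A change of $T$ by a bounded factor is absorbed by increasing $C$.

\begin{lemme}
\label{finite}
The number of points of $\R_C(q,T)$ in an interval of length $3T$ is bounded in terms of $C$ only.
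\end{lemme}
{\bf Proof.} Let $h=T/(4C)$. Choose a witness $I$ for each $t$, and sort the points according to the integer parts of $t/h$, $\min I/h$ and $\max I/h$. The number of classes is bounded. Suppose one class contains three points. The intersection $J$ of their witnesses has length at least $2h$. On the intersection of any two of the witnesses, $x$ has a period less than $h$, namely the difference of the two values of $t$. By the theorem of Fine and Wilf it also has there the least period $\pi$ of $x_J$.

Let $J^*\supset J$ be the largest interval on which $x$ has period $\pi$. It contains none of the three witnesses, so two of them leave $J^*$ on the same side. Their intersection is then not contained in $J^*$, a contradiction. \fin

Suppose $\alpha>1$. For a live position $i$, consider the maximal blank block preceding the first non-blank symbol of the tile $[y_i]_n$. Its length is a sum of terms $\suf_n$, $\ell_n$ and $\pre_n$ of letters. So either it is $o(T_n)$, or it is at least $cT_n$ for $n\geq n_1$, where $c>0$ and $n_1$ do not depend on $i$. In the second case we call $i$ {\it isolated on the left}. Isolation on the right is defined likewise.

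The {\it type} of $i$ consists of $y_i$ and of these two pieces of information. We call $i$ {\it anchored} if $y_i$ is fast or $i$ is isolated on some side. Let $\bar\imath$ be the first position with the type of $i$, and put
$$
R_n(i)=P_n(i)-P_n(\bar\imath)=\ell_n(y_{[\bar\imath,i)}).
$$

\begin{lemme}
\label{anchor}
Let $\alpha>1$.
\begin{enumerate}
\item The type of a live position $i$ is determined by the type of $i^+$ and by $w(i)$. If $i$ is anchored, so is $i^+$.
\item For $C$ large, $R_n(i)\in\R_C(0,T_n)$ for all $n$ and all anchored $i$.
\item There are infinitely many anchored positions. For one of them, $S_n=R_n(i)$ is a scale with $S_n\sim cT_n$, $c>0$.
\end{enumerate}
\end{lemme}
{\bf Proof.} (1) Each of the two blank blocks attached to $i$ at level $n$ is either the corresponding block of $i^+$ at level $n+1$, or a run inside $[y_{i^+}]_{n+1}$. If $y_{i^+}$ is slow, so is $y_i$, and these inner runs have length $o(T_n)$.

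(2) If $y_i$ is fast, take the tile $[y_{\bar\imath}]_n$ as witness and use Lemma \ref{period}. If $i$ is isolated on the left, take the first non-blank symbol of this tile together with the $\lfloor cT_n\rfloor$ blanks before it. The right side is symmetric. There are finitely many positions $\bar\imath$, and the values $n<n_1$ are covered by increasing $C$.

(3) By Lemma \ref{period}, fast letters occur infinitely often in $y$. Each occurrence is anchored, or else it is dead and the next live position is anchored. Take $i$ so large that $y_{[\bar\imath,i)}$ contains a fast letter. \fin

\section{Two sources of undecidability.}
\label{undec}

\begin{lemme}
\label{pattern}
Suppose two formulas of a structure $\M$ define, from parameters, a finite set $Z$ and a binary relation $\sim$. Suppose that for every word $a_1\cdots a_s$ on $\NN$ some parameters give $Z=\{z_1<\dots<z_s\}$, with $z_i\sim z_j$ equivalent to $a_i=a_j$ for $i<j$. Then $\M$ is undecidable.
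\end{lemme}
{\bf Proof.} Restrict $\sim$ to increasing pairs, then make it reflexive and symmetric. We define a directed graph. Its vertices are the elements of $Z$, other than the first, that are related to no earlier element. There is an edge from $z$ to $z'$ if two consecutive elements of $Z$ are related to $z$ and $z'$ respectively. This graph is always finite. Every directed graph on $\{1,\dots,r\}$ is obtained, from the word $0102\cdots0r$ followed by one word $0ab$ for each edge $(a,b)$. So a decision procedure for $\M$ would tell whether a sentence on one binary relation has a finite model. By Trakhtenbrot's theorem \cite{Tr} this is impossible. \fin

\subsection{Independent scales.}

\begin{prop}
\label{two}
A structure which defines two scales $S$ and $S'$, with multiplicatively independent ratios $\alpha$ and $\beta$, is undecidable.
\end{prop}
{\bf Proof.} Let $t_m$ be the element of $\beta^{-m}\alpha^{\ZZ}$ in $[1,\alpha)$, and let $H_m=t_m+\beta^{-m}[1,2]$. The numbers $\log_\alpha t_m$ form an orbit of an irrational rotation. Let $Q$ run through the denominators of the convergents of its angle. There is $c>0$ with the following two properties. The points $t_0,\dots,t_{Q-1}$ are at least $c/Q$ apart. For each interval $I\subset(1,\alpha)$ and $Q$ large, at least $c|I|Q$ integers $m\in[Q/4,Q/2]$ have $t_m$ in the middle third of $I$. Fix $C>4c^{-2}/(1-\beta^{-1})$.

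\medskip

{\it Claim. Let $I\subset(1,\alpha)$ and $J\subset(1,2)$ be open intervals with $|I|\geq C\beta^{-M}$. There are $m$ and $Q$ with $M\leq m<Q$ such that $I'=t_m+\beta^{-m}J$ is contained in $I$, has length at least $C\beta^{-Q}$, and meets no $H_k$ with $M\leq k<Q$, $k\neq m$.}

\medskip

Take $Q$ large and $m$ among the $c|I|Q$ integers above. Only the last condition needs proof. If $H_m$ meets $H_k$, then $c/Q\leq|t_m-t_k|\leq2\beta^{-\min(k,m)}$. As $m\geq Q/4$, this forces $k<m$. So each $k$ excludes at most $4\beta^{-k}Q/c$ values of $m$. Summing over $k\geq M$ gives fewer than $c|I|Q$, which proves the claim.

Let $a_1\cdots a_s$ be a word on $\{0,\dots,r\}$. Put $\eta=1/(r+2)$, and let $J_i$ be the open interval with centre $1+(a_i+1)\eta$ and radius $\eta/8$. Start from an open interval $I_0$ with closure in $(1,\alpha)$ and from $M_0$ large. Apply the claim to $J_1,\dots,J_s$ in turn, each time replacing $(I,M)$ by $(I',Q)$. Let $t$ be a point of the last interval, and $M_1$ the last value of $Q$.

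For $m\geq M_0$, the relation $t\beta^m-\alpha^n\in[1,2]$ means that $\alpha^n\beta^{-m}=t_m$ and $t\in H_m$. Hence it has exactly $s$ solutions $(m_i,n_i)$ with $M_0\leq m<M_1$. They satisfy $m_1<\dots<m_s$ and $t\beta^{m_i}-\alpha^{n_i}\in J_i$.

There are pairs $N,N'\to\infty$ with $S'_{N'}/S_N\to t$. Indeed, start from large indices for which this quotient lies in $[1,2\alpha]$. By density of $\alpha^{\ZZ}\beta^{\ZZ}$, shifts of the indices bounded in terms of $\epsilon$ bring it within $\epsilon$ of $t$.

Put $K=S_N$. Along these pairs, $(S'_{N'+m}-S_{N+n})/K\to t\beta^m-\alpha^n$. For $M_0\leq m<M_1$ this quotient can lie in $[1,2]$ only for bounded $|n|$, since we may assume $\beta^{M_0}>4$. Let $Z$ be the set of the $z=S'_{N'+m}$, $M_0\leq m<M_1$, such that $z-d$ is a value of $S$ for some $d\in[K,2K]$, and let $d(z)$ be the least such $d$. For $N$ large, $Z=\{z_1<\dots<z_s\}$ and $d(z_i)/K\in J_i$. Let $z\sim z'$ mean $|d(z)-d(z')|\leq E$, where $E=\lfloor\eta K/2\rfloor$ is one more parameter. Lemma \ref{pattern} applies. \fin

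\subsection{Slowly growing functions.}

We say that $\M$ has {\it Property} (W) if, for some $B$, it defines a set $\Lambda$ which meets every interval $[T,BT]$, $T\geq1$, and whose finite subsets all belong to one definable family. A structure which counts in some base has (W). A family of sets of positive integers is {\it lacunary} if its members have a uniformly bounded number of points in the intervals $[T,2T]$.

\begin{lemme}
\label{select}
Suppose $\M$ has {\rm (W)}, and let $\mathcal F$ be a lacunary definable family.
\begin{enumerate}
\item The finite subsets of members of $\mathcal F$ form a definable family. In particular, so do the finite sets of indices of a definable scale.
\item If a scale is a recurrence sequence, and each of its initial segments lies in a member of $\mathcal F$, then it is definable.
\item Let ${\mathcal C}(n)$ be sets of bounded cardinality, definable from the index $n$ of a definable scale and from parameters. Then one can quantify over finite sequences $t_n\in{\mathcal C}(n)$, $n\leq N$. A recurrence sequence $W$ with $W_n\in{\mathcal C}(n)$ for all $n$ is a definable function of the index.
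\end{enumerate}
\end{lemme}
{\bf Proof.} A point of a member of $\mathcal F$ is determined by the next point of $\Lambda$ and by a bounded rank. So a finite subset is described by boundedly many finite subsets of $\Lambda$. This gives (1). In (3), the sequence $(t_n)$ is described by the word of its ranks in the sets ${\mathcal C}(n)$. In (2) and (3), an initial segment of a recurrence sequence is recognized by its first terms and by the recurrence. \fin

\begin{prop}
\label{slow}
Let $\M$ be decidable with {\rm (W)}, and let $S$ be a definable scale. Let $F:\NN\to\NN$ be a non-decreasing definable function of the index, with $F(n+1)=O(F(n)+1)$ and $F(n)=o(S_n)$. Then $F$ is bounded.
\end{prop}
{\bf Proof.} Otherwise $h(k)=\min\{n;F(n)\geq S_k\}$ is a non-decreasing definable map on the indices, and $h(k)-k\to\infty$. As $F(h(k))=O(S_k)$, there is $c$ such that $h(k+c)>h(k)$ for $k$ large. So large indices at distance at least $c^{j+1}$ have images at distance at least $c^j$.

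Let $a_1\cdots a_s$ be a word on $\{0,\dots,r\}$. Take $k_0$ large, with $h(k_0)\geq k_0+(r+1)c^s$, and put $k_a=k_0+ac^s$. For $i\leq s$ we get
$$
h^i(k_0)<h^i(k_1)<\dots<h^i(k_r)<h^{i+1}(k_0).
$$
The indices $z_i=h^i(k_{a_i})$ increase. For $i<j$, the index $z_j$ is in the $h$-orbit of $z_i$ if and only if $a_i=a_j$. By Lemma \ref{select}(1), the orbit relation is definable and the sets $\{z_1,\dots,z_s\}$ belong to one definable family. This contradicts Lemma \ref{pattern}. \fin

\begin{coro}
\label{lrs}
Let $\M$ and $S$ be as above. A recurrence sequence $W$ which is a definable function of the index and is $o(S_n)$ is bounded. If $S_n=\ell_n(w)$ for a word $w$, the polynomial $p$ in {\rm (\ref{growth})} is constant.
\end{coro}
{\bf Proof.} For the first assertion take $F(n)=\max_{j\leq n}|W_j|$. For the second let $\Pi$ be the minimal polynomial of $\rho$. If $p$ had degree $d\geq1$, then $|(\Pi S)_n|\asymp n^{d-1}\rho^n$ would contradict the first. \fin

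\section{The eigenvalue is visible: proof of Theorem \ref{strong}.}
\label{sec1}

In this section $x$ is reduced and we keep the notation of Section \ref{prelim}.

\begin{prop}
\label{count}
Let $a$ be branching. Write $\sigma(a)=wuaw'$, where $u$ begins with $a$, and put $L_n=\ell_n(u)$. Then $(\NN,+,x)$ counts in base $L$, and it defines the scale $S$ of Lemma \ref{anchor}.
\end{prop}
{\bf Proof.} Note that $\alpha>1$. We have $\ell_n(a)\leq L_n\leq\ell_{n+1}(a)-\ell_n(a)$. So $L$ is a scale, $L_{n+1}\leq BL_n$ for some integer $B$, and
\begin{equation}
\label{super}
L_j+\dots+L_{k-1}\leq L_k-\ell_j(a)\qquad(j\leq k).
\end{equation}
For $T\geq L_0$ define $j(T)$ by $L_{j(T)}\leq T<L_{j(T)+1}$.

Given $N$, choose an interval $I_N$ with $x_{I_N}=[a]_N$. For $j<N$, let $I_j\subset I_{j+1}$ carry the copy of $[a]_j$ which follows the prefix $[w]_j$. Take $q\in I_0$. By descending induction on $j$, we have $x_{I_j+L_Z}=[a]_j$ for all $Z\subset[j,N)$. By Lemma \ref{period} there is $C$, independent of $N$, such that
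\begin{equation}
\label{ip}
L_Z\in\R_C(q,T)\quad\hbox{whenever}\quad L_0\leq T\leq L_N\ \hbox{ and }\ Z\subset[j(T),N).
\end{equation}
The sets $\Lambda(q)=\{t\geq1;t\in\R_C(q,t)\}$ form a lacunary definable family, by Lemma \ref{finite} applied to $2C$. By Lemma \ref{anchor} we can fix $C$ so large that $\Lambda=\Lambda(0)$ contains all the $S_n$. We now omit $C$ from the notation.

\medskip

{\bf First step: an approximate coding of finite sets.} Take $s$ such that $2^s$ exceeds the bound of Lemma \ref{finite}. Take a rational $\delta\in(0,1/2)$ with $\ell_{j(T)-s}(a)>4\delta T$ for all $T\geq L_s$, and an integer $K\geq\max(1/\delta,B^{s+1})$. Call a set {\it separated} if the quotients of its consecutive elements exceed $K$. Put $\Lambda'=\Lambda\cap[L_s,\infty)$.

Let $Y\subset\Lambda'$ be finite, non-empty and separated. Choose $N$ with $L_N>\max Y$, and $q$ as above. We build an integer $t$ by starting from $0$ and running through $Y$ in decreasing order. At $T\in Y$ we add one of the $2^s$ numbers $L_Z$ with $Z\subset[j(T)-s,j(T))$. By (\ref{super}) they lie in $[0,T)$ and are more than $4\delta T$ apart. So we can choose one for which the new total is at distance more than $2\delta T$ from $\R(q,T)$. Put
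$$
Y^*=\{T\in\Lambda';\ T\leq\max Y,\ {\rm dist}(t,\R(q,T))>\delta T\}.
$$
These sets belong to one definable family. We claim that
\begin{equation}
\label{approx}
Y\subset Y^*\subset\bigcup_{T\in Y}[T/K,KT].
\end{equation}

If $T>KT'$ then $j(T)-s>j(T')$, so the sets $Z$ used are disjoint. For any $T$, the elements of $Y$ below $T/K$ contribute less than $T/K\leq\delta T$ in total, by (\ref{super}). This gives the first inclusion. Suppose $Y$ does not meet $[T/K,KT]$. The total contribution of the elements above $KT$ belongs to $\R(q,T)$ by (\ref{ip}). So $T\notin Y^*$, which gives the second inclusion.

\medskip

{\bf Second step: Property (W).} Fix an infinite subset of $\Lambda'$ whose consecutive quotients are bounded and exceed $K^3$. Let $Y_0$ be a long initial segment of it, and put
$$
G=\{T\in Y_0^*;\ Y_0^*\cap[T/K,T)=\emptyset\}.
$$
The set $G$ is separated, and by (\ref{approx}) it meets $[T/K,T]$ for every $T\in Y_0$. Again by (\ref{approx}), every non-empty $Y\subset G$ equals $Y^*\cap G$. So all subsets of these sets $G$ belong to one definable family.

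The set $\Lambda$ has boundedly many points before $G$ and between two consecutive points of $G$. Hence any subset of $\Lambda\cap[1,\max G]$ is described by boundedly many subsets of $G$. As $\max G$ is arbitrarily large, (W) holds.

\medskip

{\bf Third step: sums.} By (\ref{ip}), $\Lambda(q)$ contains $L_0,\dots,L_{N-1}$. So Lemma \ref{select}(2) shows that $L$ and $S$ are definable. Moreover $t=L_Z$ if and only if there are $q$, an index $N$ with $Z\subset[0,N)$, and a sequence $t_j\in\R(q,L_j)\cap[t-L_j,t]$, $j\leq N$, such that
$$
t_0=t,\qquad t_N=0,\qquad t_j-t_{j+1}={\bf 1}_Z(j)L_j .
$$
Indeed these equations force $t=L_Z$. Conversely $t_j=L_{Z\cap[j,N)}$ is such a sequence, by (\ref{super}) and (\ref{ip}). The condition is definable by Lemmas \ref{finite} and \ref{select}(3). \fin

\begin{prop}
\label{scale}
If $\alpha>1$, then $(\NN,+,x)$ defines a scale of ratio $\alpha^{1/r}$ for some integer $r\geq1$.
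\end{prop}
{\bf Proof.} By Proposition \ref{count} we can suppose that no letter is branching. Lemma \ref{period} then gives a fast dead letter $b$. The blank word $[b]_n$ occurs in $x$ before a non-blank symbol at a position $O(T_n)$. So for some $\epsilon_0>0$, infinitely many runs have length at least $\epsilon_0$ times their end.

Let $e=(i,j)$ be a joint. We have $p_n(e)\sim c_eT_n$ with $c_e>0$, and $g_n(e)/p_n(e)$ has a limit $\rho(e)$. Uniformly in $e$ and $n$, we have $g_n(e)=O(T_n)$ and $p_n(e)\geq cf(j)T_n$. Here $f(j)$ is the number of fast letters in $y_{[0,j)}$, and it tends to infinity. So for each $\epsilon>0$, only finitely many joints satisfy $g_n(e)\geq\epsilon p_n(e)$ for some $n$.

Choose a rational $\epsilon\in(\epsilon_0/2,\epsilon_0)$ different from all the $\rho(e)$. The set $X$ of the ends $p$ of the runs of length at least $\epsilon p$ is definable. Up to a finite set it equals $\{p_n(e);e\in E,n\in\NN\}$, where $E=\{e;\rho(e)>\epsilon\}$ is finite and non-empty.

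Divide the $c_e$, $e\in E$, by one of them, and put $\Gamma=\bigcup_{e\in E}c_e\alpha^{\ZZ}$. The group $H=\{\gamma>0;\gamma\Gamma=\Gamma\}$ lies between $\alpha^{\ZZ}$ and $\Gamma$, so it is generated by some $\alpha^{1/r}$. We have $c_e\in H$ if and only if $\Gamma/c_e$ contains the finitely many points of $\Gamma\cap[1,\alpha)$. On compact subsets of $(0,\infty)$, the sets $X/p_n(e)$ converge to $\Gamma/c_e$. Hence, for $n$ large, $c_e\in H$ if and only if $X/p_n(e)$ meets fixed small rational intervals around all these points.

It follows that $X'=\{p_n(e);e\in E,c_e\in H,n\in\NN\}$ is definable. Take a small rational $\eta>0$, and keep the points $p\in X'$ such that $X'$ does not meet $[(1-\eta)p,p)$. They form a scale of ratio $\alpha^{1/r}$. \fin

{\bf Proof of Theorem \ref{strong}.} By Lemma \ref{reduce} and Proposition \ref{scale}, the structure defines two scales whose ratios are positive rational powers of $\alpha$ and $\beta$. Proposition \ref{two} concludes. \fin

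\section{Expansions of B\"uchi arithmetic: proof of Theorem \ref{maximal}.}
\label{sec2}

If $x$ is $U$-automatic, it is definable in the decidable structure $\B_U$. Conversely, suppose $\M=(\B_U,x)$ is decidable, and let $\theta$ be the root of $U$. The structure $\M$ has (W). We must define $x$ in $\B_U$. This is clear if $x$ is ultimately periodic, so by Lemma \ref{reduce} we can suppose $x$ reduced.

\medskip

{\bf First step: $\alpha>1$.} Suppose $\alpha=1$, so that $T_n\asymp n^D$. No letter is branching, so the orbit closure of $x$ is countable and contains a periodic point. This point is blank, hence the runs are unbounded. Therefore $\max_eg_n(e)\asymp n^d$ for some $d\geq1$.

By P1, each of the finitely many sequences $(g_n(e))_n$ is given by a joint with $p_n(e)\leq T_{n+2}$. The runs given by one joint are disjoint, so $d+1\leq D$. Let $G(m)$ be the greatest length of a run with end at most $m$. As $p_n(e)\geq T_n$ for all joints, we get $G(T_n)\asymp n^d$, that is, $G(m)\asymp m^{d/D}$. Then $F(n)=G(U_n)$ contradicts Proposition \ref{slow}.

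\medskip

{\bf Second step: the return times.} By Lemmas \ref{finite} and \ref{anchor}, the scale $S$ lies in the lacunary set $\{t\geq1;t\in\R_C(0,t)\}$ for $C$ large. So it is definable, by Lemma \ref{select}(2). By Proposition \ref{two}, $\alpha$ and $\theta$ are multiplicatively dependent. We start again with a power of $\sigma$, so that $\alpha=\theta^b$ for an integer $b\geq1$.

Corollary \ref{lrs} gives $D=0$. Thus $S_n/U_{bn}$ has a positive limit, the map $S_n\mapsto U_{bn}$ is definable, and we identify the indices of these two scales.

Let $\Pi$ be the minimal polynomial of $\alpha$, and $\N$ the space of rational sequences it annihilates. As $\Pi$ is irreducible, $\N$ is spanned by the shifts of any non-zero element, for instance $(U_{bn})_n$. This has two consequences. Every non-zero $W\in\N$ satisfies $|W_n|\asymp\alpha^n$. And for every $W\in\N$,
\begin{equation}
\label{eval}
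\hbox{the map } Z\mapsto\textstyle\sum_{n\in Z}W_n\hbox{ is definable in }\B_U .
\end{equation}

Fix $C$ such that $R_n(i)\in\R_C(0,S_n)$ for all $n$ and all anchored $i$. For each such $i$ we have $R_n(i)=O(S_n)$. By Lemmas \ref{finite} and \ref{select}(3), $R_n(i)$ is a definable function of $n$. The recurrence sequence $\Pi R(i)$ is $o(S_n)$ by (\ref{growth}), so it is bounded by Corollary \ref{lrs}. It is then periodic, and constant by P3. Since $\Pi(1)\neq0$, there is a unique constant $\kappa_i\in\Pi(1)^{-1}\ZZ$ such that
$$
(R_n(i)-\kappa_i)_n\in\N .
$$

{\bf Third step: the $\kappa_i$ take finitely many values.} To an anchored position $i$ we attach the {\it edge} $e$ consisting of the type of $i^+$ and the word $w(i)$. By (\ref{parent}) and Lemma \ref{anchor}(1), the sequence
$$
E_n(e)=R_n(i)-R_{n+1}(i^+)
$$
depends only on $e$, and there are finitely many edges. By the second step, $E_n(e)$ is a definable function of $n$, and $E_n(e)=E'_n(e)+\kappa(e)$ with $E'(e)\in\N$ and $\kappa(e)=\kappa_i-\kappa_{i^+}$.

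An anchored position $i<|\sigma^N(a_0)|$ has anchored ancestors $i=i_0,i_1,\dots,i_N=0$. Let $e_j$ be the edge of $i_j$. By Lemma \ref{anchor}(1), the words $e_0\cdots e_{N-1}$ so obtained form a regular language. We have $R_j(i_j)=\sum_{j\leq k<N}E_k(e_k)$, and hence $R_j(i_j)-R_0(i)=O(S_j)$, uniformly in $i$.

So, for a fixed $C'$, the integer $R_0(i)$ is the only $t$ for which there is a sequence $t_j\in\R_C(0,S_j)\cap[t-C'S_j,t+C'S_j]$ with
$$
t_0=t,\qquad t_N=0,\qquad t_j-t_{j+1}=E_j(e_j).
$$
By Lemmas \ref{finite} and \ref{select}(3), it is a definable function of the word $e_0\cdots e_{N-1}$. By (\ref{eval}), so is
$$
\kappa_i=\sum_{k<N}\kappa(e_k)=R_0(i)-\sum_{k<N}E'_k(e_k).
$$
Therefore $F(N)=\max\{|\Pi(1)\kappa_i|;\ i<|\sigma^N(a_0)|,\ i\hbox{ anchored}\}$ is definable. It is non-decreasing and $F(N+1)\leq F(N)+O(1)$. By Proposition \ref{slow} it is bounded.

\medskip

{\bf Fourth step: the other live positions.} Let $\nu(i)$ be the class of the sequence $(P_n(i))_n$ modulo $\N$. By the third step, $\nu$ takes finitely many values on the anchored positions.

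Let $i$ be live and not anchored, and let $i'<i<i''$ be the nearest anchored positions. All letters of $v=y_{(i',i'')}$ are slow, since a fast one would make some position between $i'$ and $i''$ anchored. So $\ell_n(v)=o(\alpha^n)$. The class modulo $\N$ of
$$
\ell_n(v)=P_n(i'')-P_n(i')-\ell_n(y_{i'})
$$
lies in a fixed finite set, and each class contains at most one sequence which is $o(\alpha^n)$. Hence $|v|\leq\ell_0(v)$ is bounded. So $i-i'$ is bounded, and $\nu$ takes finitely many values on the set of all live positions.

\medskip

{\bf Fifth step: a definition of $x$.} Call $(y_i,\nu(i))$ the {\it state} of a live position $i$, and let $\hat\imath$ be the first position with this state. The space $\N$ is shift-invariant. So by (\ref{parent}), the state of $i$ is determined by the pair $f$ consisting of the state of $i^+$ and the word $w(i)$. The sequence
$$
W_n(f)=\bigl(P_n(i)-P_n(\hat\imath)\bigr)-\bigl(P_{n+1}(i^+)-P_{n+1}(\widehat{i^+})\bigr)
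$$
depends only on $f$ and belongs to $\N$.

As in the third step, the live positions are described by the words $f_0\cdots f_{N-1}$ of a regular language, and
$$
P_0(i)=P_0(\hat\imath)+\sum_{k<N}W_k(f_k).
$$
By (\ref{eval}), for each live letter $a$ the set $\{P_0(i);y_i=a\}$ is definable in $\B_U$. The sequence $x$ consists of the words $[a]_0$ placed at these positions, and is blank elsewhere. So it is definable in $\B_U$. \fin

\section{The Pisot condition: proof of Theorem \ref{converse}.}
\label{sec3}

\begin{prop}
\label{pisot}
In the setting of Proposition \ref{count}, suppose $(\NN,+,x)$ is decidable. Then the ratio $\beta$ of $L$ is a Pisot number, and its minimal polynomial annihilates $L$.
\end{prop}
{\bf Proof.} By Corollary \ref{lrs}, $L_n=c\beta^n+O(\beta'^n)$ with $\beta'<\beta$. So the real sequence $W_n=L_{n+1}-\beta L_n$ is $O(\beta'^n)$, and it is annihilated by a monic real polynomial $Q$ with $Q(\beta)\neq0$. Put $\Sigma_n=\sum_{j<n}|W_j|$.

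Let $F(n)$ be the maximum of $|\sum_{j\leq n}d_jL_{j+1}|$ over the integers $d_j$ such that
\begin{equation}
\label{kernel}
|d_j|\leq2B\quad\hbox{and}\quad\Bigl|\sum_{j\leq n}d_jL_j\Bigr|\leq2L_0 .
\end{equation}
This function is non-decreasing, and it is definable because the structure counts in base $L$. Clearly $F(n)\leq2B\Sigma_{n+1}+2\beta L_0$. Also (\ref{kernel}) implies $|\sum d_jW_j|\leq g$, where $g=F(n)+2\beta L_0$. We show that $\Sigma_n=O(g)$, using the classical stability argument for almost additive functions.

Write each $m\in[0,L_n]$ greedily as $m=r+\sum_{j\leq n}d_jL_j$, with $0\leq d_j\leq B$ and $0\leq r<L_0$. Put $f(m)=\sum d_jW_j-\lambda m$, where $\lambda=W_n/L_n$. Then $f(L_n)=0$, and
$$
|f(m+m')-f(m)-f(m')|\leq g\qquad(m+m'\leq L_n).
$$
Let $\mu=\max|f|$. Exchanging $m$ and $L_n-m$ if necessary, we find $m\leq L_n/2$ with $|f(m)|\geq\mu-g$. Then $\mu\geq|f(2m)|\geq2\mu-3g$, so $\mu\leq3g$.

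By (\ref{super}), the sums $L_Z$ with $Z\subset[0,n)$ are greedy. Choosing $Z$ according to the sign of $W_j-\lambda L_j$, we obtain
$$
\sum_{j<n}|W_j-\lambda L_j|\leq6g .
$$
Now $(Q(W-\lambda L))_j=-\lambda(Q(\beta)+o(1))L_j$. For $j=n-1-\deg Q$ this gives $|\lambda|L_n=O(g)$. Hence $\Sigma_n\leq6g+|\lambda|L_n=O(g)$.

The recurrence for $W$ gives $\Sigma_{n+2}=O(\Sigma_n+1)$. Thus $F(n+1)=O(F(n)+1)$, and also $F(n)=o(L_n)$. By Proposition \ref{slow}, $F$ is bounded, so $W_n\to0$.

An exponential polynomial tends to $0$ only if all its roots have modulus less than $1$. So the minimal polynomial of the sequence $L$, which is monic and integral, has the simple root $\beta$, and its other roots are non-zero and of modulus less than $1$. An irreducible factor not vanishing at $\beta$ would have a non-zero integer constant term of modulus less than $1$. Hence this polynomial is irreducible. \fin

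{\bf Proof of Theorem \ref{converse}.} The condition is sufficient by \cite{BH}. Suppose the structure $\M$ of the statement is decidable. By Lemmas \ref{reduce} and \ref{countable}, it defines a reduced substitutive sequence with a branching letter. By Propositions \ref{count} and \ref{pisot}, it counts in a base $L$ which is annihilated by the minimal polynomial of a Pisot number $\beta$.

This recurrence has an integer solution $U'$ with $U'_0=1$ and $U'_n\sim c\beta^n$, $c>0$. This is clear in degree one. In higher degree, take any solution with first term $1$, and add a suitable multiple of a non-zero solution with first term $0$. For $b$ large, $U_n=U'_{bn}$ is then a Pisot numeration system with root $\beta^b$.

The sequence $U$ is a rational combination of shifts of $(L_{bn})_n$. So $\M$ counts in base $U$, and it defines all the relations of $\B_U$. Each structure $(\B_U,x^{(i)})$ is therefore decidable, and $x^{(i)}$ is $U$-automatic by Theorem \ref{maximal}. \fin

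{\bf Proof of Corollary \ref{multi}.} By a theorem of Michaux and Villemaire \cite{MV}, $(\NN,+,X)$ defines a subset of $\NN$ which is not ultimately periodic. Its characteristic sequence is $U$-automatic, hence substitutive \cite{Ri}. By the first step of Section \ref{sec2} and Proposition \ref{scale}, it defines a scale. Proposition \ref{two}, applied to $\B_U$, shows that the ratio of this scale and the root of $U$ are multiplicatively dependent. The same holds for $X'$ and $U'$. We conclude by Proposition \ref{two}. \fin

{\bf Example.} For $k\geq2$, let $x$ be the fixed point beginning with $1$ of $\sigma(1)=101$, $\sigma(0)=0^k$. It is reduced, the letter $1$ is branching, and we can take $u=10$. We have
$$
|\sigma^n(10)|=\frac{(k-1)k^n+(k-3)2^n}{k-2}
$$
for $k\geq3$, and $|\sigma^n(10)|=(n+4)2^{n-1}$ for $k=2$. By Proposition \ref{pisot}, the structure $(\NN,+,x)$ is undecidable for every $k\neq3$. For $k=3$ we get the Cantor sequence, which is $3$-automatic.

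\medskip

{\bf Example.} Let $\tau(0)=0111$ and $\tau(1)=0$. The set $X=\{|\tau^n(0)|;n\in\NN\}$ is substitutive: in the fixed point $0\,111\,\tau(111)\,\tau^2(111)\cdots$, mark the first letter of each word $\tau^n(111)$. Its recurrence is irreducible, with dominant root $(1+\sqrt{13})/2$. So $X$ is effectively sparse in the sense of Semenov, and $(\NN,+,X)$ is decidable \cite{Se}. But no power of this root is a Pisot number. By Proposition \ref{two}, $X$ is recognizable in no Pisot numeration system. Thus Theorem \ref{converse} needs its hypothesis on the orbit closure, whereas Theorems \ref{strong} and \ref{maximal} apply to such sets as well.

\end{document}
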